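\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\bD}{\mathbb D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\h}{\widehat h}
\newcommand{\Prep}{\operatorname{Prep}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Av}{\operatorname{Av}}

\begin{document}
\title[A nearly linear bound for common preperiodic points]{Quantitative Rigidity and a Nearly Linear Bound for Common Preperiodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be polynomials over $\Qb$ of degrees $d,D\ge2$ with different sets of preperiodic points. Unless they are simultaneously conjugate to monomials, we prove that their energy pairing is at least $d^{-C}(1+h(f))/D$, where $C$ is an effective absolute constant. This is the exact order of magnitude in both $D$ and the height $h(f)$.

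We deduce that two complex polynomials of degrees $d$ and $D$ share either all of their preperiodic points or at most $d^CD\log D$ of them. The exponent of $D$ is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\textbf{Standing assumptions.} The polynomials $f$ and $g$ have degrees $d\ge2$ and $D\ge2$. We write $f^n$ for the $n$-th iterate and $\Prep(f)$ for the set of finite preperiodic points. The letter $C$ denotes effectively computable absolute constants. We call $(f,g)$ a \emph{monomial pair} if one affine change of coordinate turns it into $(z^d,\lambda z^D)$.

\subsection{Quantitative rigidity of Julia sets}
Suppose that $f$ and $g$ are defined over a number field. At each place $v$ they have Green functions $G_{f,v},G_{g,v}$ and equilibrium measures $\mu_{f,v},\mu_{g,v}$ on the Berkovich line. The energy pairing of Favre--Rivera-Letelier \cite{FRL06},
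\[
\langle f,g\rangle=-\sum_vN_v\iint\log|x-y|_v\,d(\mu_{f,v}-\mu_{g,v})(x)\,d(\mu_{f,v}-\mu_{g,v})(y),
\]
measures how far the two maps are from having the same Julia set at every place. Here $N_v$ is the normalized local degree. Gong--Yap \cite{GY26} proved a rigidity theorem for non-Archimedean Julia sets. By a degeneration argument, they deduced that a nonzero pairing is at least $c(d,D)$ times the height of the pair, monomial pairs aside. Ji--Yap \cite{JY26} obtained an inequality of this kind for rational maps. These proofs use ultrafilters and do not estimate $c(d,D)$.

Our first result determines how the smallest pairing depends on $D$. Put
\[
h_v=\inf\{t>0:\{G_{f,v}<t\}\text{ is connected}\},\qquad h(f)=\sum_vN_vh_v .
\]
The number $h_v$ is essentially the splitting radius used by Looper \cite{Loo21}, and $h(f)$ is invariant under conjugation. If $f$ is monic and fixes $0$, the Weil height of its coefficients is at most $d(h(f)+3)$, by Lemma~\ref{lem:green}.

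\begin{theorem}\label{thm:gap}
Let $f,g\in\Qb[z]$. If $\Prep(f)\ne\Prep(g)$ and $(f,g)$ is not a monomial pair, then
\[
\langle f,g\rangle\ \ge\ \frac{1+h(f)}{d^{C}\,D}.
\]
\end{theorem}

Monomial pairs must be excluded, since $\lambda$ can have arbitrarily small height. The quantity $D\langle f,g\rangle$ is comparable to the canonical height of the graph of $g$ for the map $(f,f)$. Theorem~\ref{thm:gap} thus gives a height gap for graphs which is independent of their degree. For $f=z^d$, such a gap up to a power of $\log D$ follows from the work of Amoroso--David \cite{AD03}.

\subsection{A nearly linear bound on common preperiodic points}
Let $M(d,D)$ be the supremum of $|\Prep(f)\cap\Prep(g)|$ over all complex polynomials of degrees $d$ and $D$ with $\Prep(f)\neq\Prep(g)$. DeMarco--Krieger--Ye \cite{DKY22} conjectured that intersections of this type are uniformly bounded, and proved it for the family $z^2+c$. Gong--Yap \cite[Theorem 1.2]{GY26} showed that $M(d,D)$ is finite. The conjecture for rational maps was then settled by Ji--Yap \cite{JY26} and by DeMarco--Mavraki \cite{DM26}. None of these three proofs gives a rate of growth in the degrees. In the other direction, Doyle--Hyde \cite{DH22} showed that $M(d,d)\ge d^2+4d+1$.

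\begin{theorem}\label{thm:prep}
For all $f,g\in\C[z]$, either $\Prep(f)=\Prep(g)$ or
\[
|\Prep(f)\cap\Prep(g)|\le d^{C}D\log D .
\]
\end{theorem}

One may of course take $d$ to be the smaller degree. The same bound holds for points of small canonical height.

\begin{theorem}\label{thm:small}
Under the hypotheses of Theorem~\ref{thm:gap}, at most $d^CD\log D$ points $x\in\Qb$ satisfy $\h_f(x)+\h_g(x)\le d^{-C}\langle f,g\rangle$.
\end{theorem}

The next proposition shows how close these statements are to being optimal.

\begin{proposition}\label{prop:sharp}
\leavevmode
\begin{enumerate}
\item Let $f\in\Qb[z]$, and suppose that $D$ is a power of $d$ or that $f=z^d$. Then some $g$ as in Theorem~\ref{thm:gap} satisfies $\langle f,g\rangle\le72(1+h(f))/D$.
\item We have $M(d,D)\ge D$ for all $d$ and $D$.
\item If $d\ge5$ is odd and $D$ is a power of $d$, then $M(d,D)>(d-3)dD$.
\end{enumerate}
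\end{proposition}

In particular $M(d,D)=D^{1+o(1)}$ as $D\to\infty$, for fixed $d$ and more generally for $d=D^{o(1)}$. By (3), some power of $d$ is needed in Theorem~\ref{thm:prep}.

\subsection{Strategy of the proof}
\subsubsection{Rigidity}
Suppose that $D\langle f,g\rangle$ is very small. Let $A=f^i\circ g$, where $i$ does not depend on $D$, and choose $n$ with $d^n\approx\deg A$. A computation with B\"ottcher coordinates shows that $A$ takes many values on a general fiber of $f^n$. Over a preperiodic point these values have small height on average. By the method of \cite{FRL06}, they are nearly equidistributed at all places.

We contradict this at each place where $h_v$ is large. There, a definite proportion of the branches of $A\circ f^{-n}$ are nearly affine and nearly preserve $\mu_{f,v}$ up to a constant factor. Two branches that are close to each other differ roughly by a translation. In characteristic zero, iterating a translation produces many disjoint sets of almost equal mass. This forces the two branches to be extremely close, so the values cluster. The principle that local symmetries of a Julia set form a discrete family goes back to Levin \cite{Lev90}. We need a version for approximate symmetries with constants independent of $D$. It is proved using the sublevel sets of the Green function, as in \cite{BH92,DM08,GY26}.

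When $h(f)$ is small we use the fibers of $f^{i-1}\circ g\circ f$ instead. At Archimedean places, the behavior at infinity prevents the values of $A$ on these fibers from equidistributing.

\subsubsection{Counting}
The usual way to pass from a lower bound on $\langle f,g\rangle$ to a count \cite{DKY22,AY23} involves the H\"older exponent of $G_g$, which deteriorates with $D$. We use only the regularity of $G_f$. An interpolation argument shows that almost all small points of $g$ have small $f$-height. A Sylvester determinant then counts the points $x$ for which $x$ and $g(x)$ both have small $f$-height. This last step is an explicit instance of a quantitative Zhang inequality; compare Mavraki--Yap \cite{MY25}.

\subsection{Further questions}
Theorem~\ref{thm:prep} falls short of the following statement by the factor $\log D$. That factor enters only in Lemma~\ref{lem:sylvester}, and we have not been able to remove it.

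\begin{conjecture}
For each $d$, the ratio $M(d,D)/D$ is bounded.
\end{conjecture}

Our exponent of $d$ is large, and we do not determine the best one. It would also be interesting to know whether a nearly linear bound holds for rational maps.

\section{Green functions and potentials}\label{sec:potentials}
Except in Lemma~\ref{lem:contact} and \S\S\ref{sec:complex}--\ref{sec:examples}, the maps $f,g$ are defined over a number field $K$, and they are conjugated so that $f$ is monic and $f(0)=0$. We enlarge $K$ whenever necessary. From now on, every sum over places includes the weights $N_v$. We set $\iota=1$ if $v$ is Archimedean and $\iota=0$ otherwise, and
\[
H_v=h_v+3\iota,\qquad H=\sum_vH_v=h(f)+3.
\]
When $v$ is fixed we write $G=G_{f,v}$, $\mu=\mu_{f,v}$ and $\cK=\{G=0\}$. Open disks are denoted by $\bD(z,r)$, and points of $\C_v$ are called classical. See \cite{Ran95,BR10} for potential theory on the complex and Berkovich lines.

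\subsection{The Dirichlet form}
We normalize the Laplacian by $\Delta\log|z|=\delta_0$ on the affine line. A function on $\mathbb P^{1,\mathrm{an}}_v$ is \emph{admissible} if it is locally a difference of continuous subharmonic functions. For such a function $u$, the energy $\|u\|^2=-\int u\,\Delta u$ is a Dirichlet integral \cite[\S\S2, 4]{FRL06}. It equals $\frac1{2\pi}\int|\nabla u|^2$ if $\iota=1$, and the integral of the squared slope against hyperbolic length if $\iota=0$.

Let $\|u\|_V^2$ be the part of this integral over an open set $V$. It is preserved by analytic isomorphisms, and $\|u\circ P\|^2=\deg P\cdot\|u\|^2$ for a polynomial $P$. If $\chi$ is admissible and supported in $V$, then
\begin{equation}\label{eq:CS}
\Bigl|\int\chi\,\Delta u\Bigr|=\Bigl|\int u\,\Delta\chi\Bigr|\le\|\chi\|\,\|u\|_V .
\end{equation}
In this notation $\langle f,g\rangle=\sum_v\|G_{f,v}-G_{g,v}\|^2$.

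\subsection{Estimates for the Green function}
Since $f$ is monic, $G(z)=\int\log|z-w|\,d\mu(w)$.

\begin{lemma}\label{lem:green}
Let $z,z'\in\C_v$ and let $j\ge0$ be an integer.
\begin{enumerate}
\item We have $|z-w|\le4^\iota e^{\max(G(z),h_v)}$ for all $w\in\cK$, and $\bigl|G(z)-\log^+|z|\bigr|\le H_v$.
\item If $|z-z'|\le e^{-jdH_v}$, then $G(z')\le G(z)+d^{-j}H_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every component of $\{G<t\}$ meets $\cK$, so this set is connected for all $t>h_v$. Its capacity is $e^t$, so its diameter is at most $4^\iota e^t$. This gives the first inequality. The second follows from it, using $0\in\cK$ and the integral formula for $G$.

(2) Put $z_i=f^i(z)$, $z_i'=f^i(z')$ and $X_i=e^{d^iG(z)}$. We show by induction that $|z_i-z_i'|\le X_ie^{-(j-i)dH_v}$ for $i\le j$. Given this for $i$, both points lie within $5^\iota e^{h_v}X_i$ of every point of $\cK$, and in particular of every root of $f$. Hence
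\[
|z_{i+1}-z'_{i+1}|\le d^{\iota}(5^\iota e^{h_v}X_i)^{d-1}|z_i-z_i'|\le(e^{H_v}X_i)^{d-1}|z_i-z_i'|,
\]
which completes the induction. For $i=j$ the integral formula gives $G(z_j')\le H_v+d^jG(z)$.
\end{proof}

For $t\ge0$, the function $\max(G,t)$ is the logarithmic potential of a probability measure $\mu_t$ on $\{G=t\}$. We have $\mu_0=\mu$ and $f_*\mu_t=\mu_{dt}$. Let $\Psi$ be subharmonic on the affine line, with $\Psi=a\log|z|+c+o(1)$ at infinity. Then $\Psi-c$ is the potential of $\Delta\Psi$, which has mass $a$. Fubini's theorem gives Jensen's formula
\begin{equation}\label{eq:jensen}
\int\Psi\,d\mu_t=c+\int\max(G,t)\,\Delta\Psi .
\end{equation}
In particular,
\begin{equation}\label{eq:jensen2}
c\le\int\Psi\,d\mu,\qquad\int\Psi\,d\mu_t\le at+\int\Psi\,d\mu .
\end{equation}

\subsection{The energy of a polynomial}
For nonconstant polynomials $A,B$ of degrees $a,b$, set
\[
u_A=G\circ A-aG,\qquad E_v(A)=\frac{\|u_A\|^2}{a},\qquad T_v(A,B)=\frac1b\int G\circ A\;d(B^*\mu).
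\]
We abbreviate $T_v(A,z)$ to $T_v(A)$, and we omit the index $v$ to denote the sum over all places. Note that $T_v(A,f^n)=T_v(A)$.

Let $\alpha$ be the leading coefficient of $A$. By \eqref{eq:jensen}, $\int G\,d(A^*\mu)=T_v(A)-\log|\alpha|$. Expanding $\|u_A\|^2$ therefore gives
\begin{equation}\label{eq:ET}
E_v(A)=2T_v(A)-\log|\alpha|,\qquad E(A)=2T(A).
\end{equation}
Since $u_{f\circ A}=d\,u_A$ and $u_{A\circ f}=u_A\circ f$, we also have
\begin{equation}\label{eq:comp}
E(f\circ A)=d\,E(A),\qquad E(A\circ f)=E(A).
\end{equation}

Suppose that $a=b$, and let $\rho=(A/B)(\infty)$. The same computation gives $T_v(A,B)-T_v(B,A)=\log|\rho|$ and $T_v(A,B)+T_v(B,A)=\|u_A-u_B\|^2/a$. Hence
\begin{equation}\label{eq:rho}
\sum_v\log^+|\rho|_v\le T(A,B)\le E(A)+E(B).
\end{equation}

Finally, $u_g=w\circ g-Dw$ for $w=G-G_{g,v}$. So $\|u_g\|$ lies between $(D-\sqrt D)\|w\|$ and $(D+\sqrt D)\|w\|$, and
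\begin{equation}\label{eq:pairing}
\tfrac1{12}D\langle f,g\rangle\le E(g)\le3D\langle f,g\rangle .
\end{equation}

\section{Equidistribution along fibers}
\subsection{The order of contact}
Let $\phi=z+O(1)$ be the formal B\"ottcher coordinate of the monic polynomial $f$, so that $\phi\circ f=(\phi)^d$. Write
\[
\phi\circ g=\lambda\,(\phi)^D\,(1+cz^{-k}+\cdots),\qquad c\ne0,
\]
where $\lambda$ is the leading coefficient of $g$. We set $k=\infty$ if $\phi\circ g=\lambda(\phi)^D$. The \emph{order of contact} $k$ does not change if we conjugate both maps by a translation or replace $g$ by an iterate. A direct computation gives
\begin{equation}\label{eq:commutator}
\phi\circ f\circ g=\lambda^{d-1}\,(\phi\circ g\circ f)\,(1+dcz^{-k}+\cdots).
\end{equation}
The next lemma is a finite-order form of a classical argument; compare \cite{SS95}.

\begin{lemma}\label{lem:contact}
Let $f,g\in\C[z]$ with $f$ monic. If $k>d^2D$, then $\Prep(f)=\Prep(g)$ or $(f,g)$ is a monomial pair.
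\end{lemma}

\begin{proof}
We may assume that $f$ is centered, so that $\phi=z+O(1/z)$. Put $\zeta=\lambda^{d-1}$. By \eqref{eq:commutator}, the polynomial $f\circ g-\zeta\,g\circ f$ is $O(1/z)$, so it vanishes. Substituting this into \eqref{eq:commutator} and using $k/(dD)>d$, we get
\[
\phi(\zeta z)=\zeta\phi(z)\bigl(1+O(z^{-d-1})\bigr).
\]
Taking $d$-th powers shows that $f(\zeta z)-\zeta^df(z)$ is $O(1/z)$, so this polynomial vanishes too.

If $f=z^d$, then $\phi=z$ and $g=\lambda z^D$. Otherwise $\zeta$ is a root of unity. Since $\phi=\lim z(f^n(z)/z^{d^n})^{1/d^n}$, we have $\phi(\zeta z)=\zeta\phi(z)$. As $k>D$, it follows that $g(\zeta z)=\zeta^Dg(z)$. Thus $f$ and $g$ descend to commuting polynomials on $\C/\langle\zeta\rangle$. Commuting polynomials of degree at least $2$ have the same preperiodic points, and hence so do $f$ and $g$.
\end{proof}

It is therefore enough to prove Theorems~\ref{thm:gap} and~\ref{thm:small} under the hypothesis
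\begin{equation}\label{eq:hyp}
k\le d^2D,
\end{equation}
which we assume through \S\ref{sec:count}.

\subsection{Values on a fiber}\label{sec:fibers}
Fix $j\ge1$. Let $A=f^{j+2}\circ g$, of degree $a$, and let $B$ be one of the two polynomials
\[
\text{(I)}\quad f^n,\ \text{where }d^{n-1}<a\le d^n;\qquad\qquad\text{(II)}\quad f^{j+1}\circ g\circ f .
\]
Let $b=\deg B$. By L\"uroth's theorem for polynomials, $A=A_1\circ W$ and $B=B_1\circ W$ for polynomials $A_1,B_1,W$ with $\Qb(A_1,B_1)=\Qb(z)$. So $A$ takes exactly $m=\deg B_1$ values on a general fiber of $B$, all equally often.

\begin{lemma}\label{lem:values}
We have $m\ge d^j$.
\end{lemma}

\begin{proof}
In both cases $(\phi\circ A)^b/(\phi\circ B)^a$ is a constant times $1+c'z^{-k}+\cdots$, with $c'\ne0$. It is also a power series in $1/W$. Hence $\deg W\le k\le d^2D$, while $b\ge d^{j+2}D$.
\end{proof}

Put $r=e^{-jdH_v}$. For $y\in\C_v$, define
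\[
U_y(z)=\frac1b\sum_{B(x)=y}\log\max(|z-A(x)|,r),\qquad\nu_y=\Delta U_y,\qquad\overline G(y)=\frac1b\sum_{B(x)=y}G(A(x)).
\]
The probability measure $\nu_y$ is carried by the closed disks of radius $r$ about the values $A(x)$. By Lemma~\ref{lem:green}(2),
\begin{equation}\label{eq:Gnu}
\int U_y\,d\mu=\int G\,d\nu_y\le\overline G(y)+d^{-j}H_v .
\end{equation}

The discriminant $\delta(y)$ of $\prod_{B_1(x)=y}(Z-A_1(x))$ is a nonzero polynomial in $y$. Choose a non-exceptional point $y_0\in\Prep(f)$ outside the orbits of the preperiodic zeros of $\delta$, and assume that $y_0\in K$ and $\delta\in K[y]$. Let $\Av_i$ be the average over $y\in f^{-i}(y_0)$, with multiplicities. These averages converge weakly to $\mu$ at every place \cite{Bro65,FRL10}. We define the \emph{discrepancy}
\[
\cD_v=\liminf_{i\to\infty}\Av_i\|U_y-G\|^2 .
\]

\begin{proposition}\label{prop:equi}
We have $\sum_v\cD_v\le2T(A,B)+(jd+2)d^{-j}H$.
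\end{proposition}

\begin{proof}
This is the regularization argument of \cite{FRL06}. The sub-mean value property gives $\int U_y\,d\nu_y\ge m^{-2}\log|\delta(y)|+m^{-1}\log r$. By \eqref{eq:Gnu} and Lemma~\ref{lem:values},
\[
\|U_y-G\|^2=2\int G\,d\nu_y-\int U_y\,d\nu_y\le2\overline G(y)+(jd+2)d^{-j}H_v-\frac{\log|\delta(y)|}{m^2}.
\]
Apply $\Av_i$ and sum over $v$. The last term disappears by the product formula. The function $\overline G$ vanishes on $\cK$ for all but finitely many $v$, and $\Av_i\overline G\to T_v(A,B)$ for every $v$. Fatou's lemma finishes the proof.
\end{proof}

\section{Polynomial puzzle pieces}
Set
\[
q=d^{400},\qquad\gamma_v=\max_{1\le i\le q}\bigl|\log|i|_v\bigr|,\qquad\text{so that}\qquad\sum_v\gamma_v\le2\log(q!)\le q^2 .
\]
In this section and the next, we fix a place $v$ with
\begin{equation}\label{eq:large}
h_v>0,\qquad h_v\ge q\gamma_v .
\end{equation}
We write $h=h_v$ and $\gamma=\gamma_v$. If $\iota=1$ then $\gamma=\log q$, so $H_v\le2h$ in all cases.

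For an integer $s\ge-1$ let $t_s=d^{-s}h$. A \emph{piece of level $s$} is a connected component of $\{G<t_s\}$. It is an open disk if $\iota=0$ and a simply connected domain if $\iota=1$. There is one piece of level $-1$, and $f$ maps each piece of level $s+1$ properly onto a piece of level $s$.

\begin{lemma}\label{lem:pieces}
Let $V$ be a piece of level $s$.
\begin{enumerate}
\item We have $\mu(V)\ge d^{-s-1}$.
\item For $i\ge3$, the piece $V$ contains at least $d^{i-3}$ pieces of level $s+i$.
\item Let $V'\subset V$ be a piece of level $s+1$, let $z\in V'$ be classical, and let $0\le\ell\le\frac{t_s}{2\mu(V)}-5\iota$. Then $\bD(z,e^\ell\diam V')\subset V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from $f^*\mu=d\cdot\mu$ and $f^{s+1}(V)\supset\cK$.

(2) Let $N(t)$ be the number of components of $\{G<t\}$. It is nonincreasing in $t$, and $N(t)\ge2$ for $t<h$. After applying $f^{s+1}$, it suffices to prove that $N(t_i)\ge d^{i-2}$ for $i\ge2$. If $\iota=1$, the Riemann--Hurwitz formula shows that the preimage under $f^{i-1}$ of two pieces of level $1$ has more than $d^{i-1}$ components.

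Suppose that $\iota=0$. Here $f$ may be wildly ramified, so we use an integrated form of this argument. The slope of $G$ at the boundary point of a disk, with respect to the logarithm of the radius, is the mass of the disk. The measure $\mu_t$ is obtained by moving the mass of each component of $\{G<t\}$ to its boundary point. Hence $t\mapsto\int\log\diam(\xi)\,d\mu_t(\xi)$ is a primitive of $N(t)$, where $\diam(\xi)$ is the radius of the disk defining $\xi$.

If that disk has center $x$ and radius $\varrho$, and $f=\sum c_l(z-x)^l$, then $\diam f(\xi)=\max_{l\ge1}|c_l|\varrho^l$ and $\varrho|f'(\xi)|=\max_{l\ge1}|lc_l|\varrho^l$. Therefore
\[
0\le\log\diam f(\xi)-\log\diam(\xi)-\log|f'(\xi)|\le\gamma .
\]
Integrate against $\mu_t$ and apply \eqref{eq:jensen} to $\log|f'|$. With $J(t)=\int_t^{dt}(N(u)-1)\,du$, we obtain
\[
0\le J(t)-\log|d|-\sum_{f'(x)=0}(G(x)-t)^+\le\gamma .
\]
The sum is nonincreasing in $t$. So for $t\le h/d$,
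\[
(d-1)tN(t)\ge J(t)\ge J(h/d)-\gamma\ge\tfrac12(1-1/d)h .
\]
This gives $N(t_i)\ge d^{i-1}/2\geq d^{i-2}$.

(3) If $\iota=0$, then $G$ increases by at least $t_s/2$ from $\partial V'$ to $\partial V$, with slope at most $\mu(V)$. The claim follows.

If $\iota=1$, the function $\min(1,(t_s-G)/(t_s-t_{s+1}))$ equals $1$ on $V'$ and $0$ on $\partial V$. Its energy on $V$ is $\mu(V)/(t_s-t_{s+1})$. So the ring $V\setminus\overline{V'}$ has modulus at least $(\ell+5)/2\pi$. By Teichm\"uller's theorem \cite[Chapter 4]{Ahl73}, a ring separating $\{0,-1\}$ from $\{w,\infty\}$ has modulus at most $\frac1{2\pi}\log(16(|w|+1))$. Hence the distance from $z$ to $\partial V$ is at least $\frac12(e^{\ell+5}/16-1)\diam V'\geq e^\ell\diam V'$.
\end{proof}

To a piece $V$ of level $s$ we attach the admissible function $\chi_V$ which equals $1-G/t_s$ on $V$ and $0$ elsewhere. Let $\mu_V^\partial$ be the balayage of $\mu|_V$ onto $\partial V$. The sum of these measures over all pieces of level $s$ is $\mu_{t_s}$, and
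\begin{equation}\label{eq:chi}
\int\chi_V\,d\mu=\mu(V),\qquad\Delta\chi_V=\frac{\mu_V^\partial-\mu|_V}{t_s},\qquad\|\chi_V\|^2=\frac{\mu(V)}{t_s}.
\end{equation}

\section{Quantitative rigidity}
The following proposition is the main local input. None of its constants depends on $D$.

\begin{proposition}\label{prop:local}
Take $j\ge70$ and $B=f^n$ as in case \textup{(I)} of \S\ref{sec:fibers}. If $v$ satisfies \eqref{eq:large} and $E_v(A)\le h_v/q$, then $\cD_v\ge h_v/q$.
\end{proposition}

The proof occupies this section. Put
\[
\kappa=a/d^n\in(1/d,1],\qquad\ell=d^{-70}h,\qquad\eta=e^{-\ell/2},\qquad\Lambda=d^{10}h .
\]
Then $\ell\ge d^{330}\gamma$, so $\eta<1$ and $\eta\le e^{-10\gamma}$. Lemma~\ref{lem:pieces}(3) applies with this $\ell$ to all pieces of level at most $60$. It also applies to pieces of level at most $n+60$ and mass at most $d^{-n}$.

In this section $O(X)$ denotes a quantity of absolute value at most $1000^\iota X$. An analytic map $\varphi$ is \emph{$\theta$-affine} with slope $c\ne0$ on a set if
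\[
|\varphi(z)-\varphi(z')-c(z-z')|\le\theta|c||z-z'|
\]
for all classical $z,z'$ in that set. If $\theta<2^{-\iota}$, such a map is injective, and its image of any disk $\bD(z,R)$ in the set contains $\bD(\varphi(z),2^{-\iota}|c|R)$.

\subsection{Nearly affine branches}
Call a piece $W$ of level $n+5$ \emph{good} if it contains no critical point of $A$ or of $f^n$, and
\[
\mu(W)\le d^{-n},\qquad\|u_A\|_W^2\le h/q,\qquad\int G\circ A\;d\mu_W^\partial\le2hd^{-n}.
\]
We have $\|u_A\|^2\le d^nh/q$. By \eqref{eq:jensen2}, $\int G\circ A\,d\mu_{t_{n+5}}\le at_{n+5}+T_v(A)\le2h$, because $T_v(A)\le E_v(A)$. So each of the five requirements fails for at most $d^n$ pieces. There are at least $d^{n+3}$ pieces of level $n+5$, and therefore at least $d^n$ good ones. In each good piece choose pieces $W\supset W'\supset W''$ of levels $n+6$ and $n+7$.

\begin{lemma}\label{lem:affine}
Let $W$ be good and let $\varphi$ be $A$ or $f^n$.
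\begin{enumerate}
\item We have $|\varphi|\le e^\Lambda$ on $W'$.
\item If $X\subset W$ is a piece of level $n+s$ with $7\le s\le60$, then $\diam\varphi(X)>e^{-70dH_v}\ge e^{-\Lambda}$.
\item The map $\varphi$ is $\eta$-affine on $W''$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For $f^n$ this follows from Lemma~\ref{lem:green}(1). On $W$, the function $G\circ A$ is bounded by the harmonic extension of its boundary values. That extension is nonnegative, and its integral against $\mu|_W$ is at most $2hd^{-n}$. By Lemma~\ref{lem:pieces}(3) and Harnack's inequality, it varies by a factor of at most $3$ on $W'$. Since $\mu(W')\ge d^{-n-7}$, we get $\log|A|\le6d^7h+H_v\le\Lambda$ on $W'$.

(2) Otherwise $G\circ\varphi$ varies by at most $2d^{-70}h$ on $\overline X$, by Lemma~\ref{lem:green}(2). The function $(\deg\varphi)G$ vanishes on $\cK$ and is at least $d^{-61}h$ on $\partial X$. So \eqref{eq:chi} gives
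\[
\Bigl|\int u_\varphi\,\Delta\chi_X\Bigr|\ge d^{-62}h\,\|\chi_X\|^2 .
\]
By \eqref{eq:CS}, the left side is at most $\|\chi_X\|\sqrt{h/q}$; note that $u_{f^n}=0$. Since $\|\chi_X\|^2\ge1/(dh)$, we get $q\le d^{125}$, which is false.

(3) Let $x\in W''$ be classical and let $\varrho=\diam W''$. The disk $\bD(x,e^\ell\varrho)$ lies in $W'$, so $\varphi'$ has no zero there.

Suppose that $\iota=1$. By (1), $|\varphi'|\le e^\Lambda/\varrho$ on $\bD(x,e^\ell\varrho/2)$. By (2), $|\varphi'(x')|\ge e^{-\Lambda}/\varrho$ for some $x'$ with $|x'-x|\le\varrho$. Apply the Borel--Carath\'eodory inequality to $\log(\varphi'/\varphi'(x'))$. It gives $|\varphi'(z)/\varphi'(x')-1|\le40\Lambda e^{-\ell}\le\eta$ for $|z-x|\le\varrho$, as required.

Suppose that $\iota=0$, and write $\varphi=\sum c_i(z-x)^i$. As $\varphi'$ has no zero, $|ic_i|(e^\ell\varrho)^{i-1}\le|c_1|$. Thus $|c_i|\varrho^i\le e^{\gamma-\ell}|c_1|\varrho$ for $2\le i\le q$. For $i>q$, (1) gives $|c_i|\varrho^i\le e^{\Lambda-q\ell}\le e^{-\Lambda-\ell}$. By (2), $\max_{i\ge1}|c_i|\varrho^i\ge e^{-\Lambda}$. So this maximum is attained at $i=1$, and all the other terms are at most $\eta|c_1|\varrho$.
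\end{proof}

There are at most $d^8$ pieces of level $7$. So one of them, say $V$, equals $f^n(W'')$ for at least $d^{n-8}$ good pieces $W$. Each of these gives an $O(\eta)$-affine map
\[
\tau=A\circ(f^n|_{W''})^{-1}\quad\text{on }V .
\]
We count these \emph{branches} according to $W$, even if some of them coincide as maps. We have $G\circ\tau-\kappa G=u_A\circ(f^n|_{W''})^{-1}$. If $\chi$ is admissible and compactly supported in $V$, and $\|\chi\|^2\le d^{60}/h$, then \eqref{eq:CS} gives
\begin{equation}\label{eq:mass}
\Bigl|\int\chi\circ\tau^{-1}\,d\mu-\kappa\int\chi\,d\mu\Bigr|\le d^{-170}.
\end{equation}
Here $\chi\circ\tau^{-1}$ is extended by zero. This applies to $\chi_X$ for each piece $X\subsetneq V$ of level at most $60$.

\subsection{Clustering of branches}
Choose two pieces of level $11$ in $V$. Inside them choose pieces $V_1,V_2$ of level $12$, and classical points $y_i\in V_i$. By Lemma~\ref{lem:pieces}(3), $\diam V_i\le\eta^2|y_1-y_2|$.

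By \eqref{eq:mass}, every branch satisfies $\mu(\tau(V_i))\ge d^{-15}$. So some point lies in a proportion at least $d^{-30}$ of the open sets $\tau(V_1)\times\tau(V_2)$. We obtain a family $\cF$ of at least $d^{n-38}$ branches and classical points $w_1,w_2$ with $w_i\in\tau(V_i)$ for all $\tau\in\cF$. Each $\tau\in\cF$ has slope
\[
\frac{w_2-w_1}{y_2-y_1}\,(1+O(\eta)).
\]
Fix $\tau_0\in\cF$. Recall that $\bD(y_1,\eta^{-2}\diam V_1)\subset V$. For $\tau\in\cF$, the map $\sigma=\tau_0^{-1}\circ\tau$ is therefore defined on $\bD(y_1,\eta^{-1}\diam V_1)$. It is $O(\eta)$-affine with slope $1$, and it moves the points of $V_1$ by $O(\diam V_1)$.

By Lemma~\ref{lem:pieces}(2), $V_1$ contains a piece $Z$ of level $56$ with $\mu(Z)\le d^{-41}$. Choose pieces $Z\supset Z_1\supset Z_2\supset Z_3$ of levels $57$, $58$ and $59$.

\begin{lemma}\label{lem:cluster}
For every $\tau\in\cF$ and every classical $y\in Z_3$, we have $\tau(y)\in\tau_0(Z_2)$.
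\end{lemma}

\begin{proof}
Suppose that $\sigma(y)\notin Z_2$, and put $\beta=\sigma(y)-y$. Then $\beta=O(\diam V_1)$, and $\diam Z_3\le\eta^2|\beta|$ by Lemma~\ref{lem:pieces}(3). By induction on $i\le q$, the set $\sigma^i(\overline{Z_3})$ lies in the domain of $\sigma$, and
\[
\sigma^{i+1}(y)-\sigma^i(y)=\beta\,(1+O(q^\iota\eta)),\qquad\diam\sigma^i(Z_3)\le2^\iota\diam Z_3 .
\]
Thus $\sigma^i(Z_3)$ lies within $O(q^{2\iota}\eta|\beta|)$ of $y+i\beta$. These centers are at least $e^{-\gamma}|\beta|$ apart. Hence the sets $\sigma^i(Z_3)$ with $0\le i\le q$ are pairwise disjoint.

The functions $\chi_i=\chi_{Z_3}\circ\sigma^{-i}$ therefore have sum at most $1$. They all have the same energy, and $\chi_i\circ\tau^{-1}=\chi_{i+1}\circ\tau_0^{-1}$. Applying \eqref{eq:mass} to $\tau$ and to $\tau_0$ gives
\[
\Bigl|\int\chi_{i+1}\,d\mu-\int\chi_i\,d\mu\Bigr|\le d^{-168}.
\]
Since $\int\chi_0\,d\mu\ge d^{-60}$, we get $\int\chi_i\,d\mu\ge d^{-61}$ for all $i\le d^{62}$. This is impossible, because $\mu$ has mass $1$.
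\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $y\in Z_3$ be classical. By Lemma~\ref{lem:cluster}, at least $d^{n-38}$ points $x\in f^{-n}(y)$ satisfy $A(x)\in\tau_0(Z_2)$. By Lemma~\ref{lem:affine}(2), $r<\diam\tau_0(Z_2)$. So the closed disks of radius $r$ about these values lie in $\tau_0(Z_1)$, by Lemma~\ref{lem:pieces}(3). The function $\chi=\chi_Z\circ\tau_0^{-1}$ is at least $1/2$ there. Together with \eqref{eq:mass}, this gives
\[
\int\chi\,d\nu_y\ge d^{-39},\qquad\int\chi\,d\mu\le d^{-40}.
\]
Since $\|\chi\|^2\le d^{56}/h$, inequality \eqref{eq:CS} yields $\|U_y-G\|^2\ge d^{-136}h$. The set $Z_3$ is open and has mass at least $d^{-60}$. Therefore $\cD_v\ge d^{-196}h$.
\end{proof}

\section{Uniform bounds on common preperiodic points}
In this section $E=E(g)$ and $E_v=E_v(g)$.

\subsection{Lower bounds for the global energy pairing}
We need one bound for large heights and one for small heights.

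\begin{proposition}\label{prop:big}
We have $H\le q^4+q^3E$.
\end{proposition}

\begin{proof}
Use case (I) of \S\ref{sec:fibers} with $j=420$. By Proposition~\ref{prop:local}, every place satisfies
\[
h_v\le q\,(\gamma_v+E_v(A)+\cD_v).
\]
We have $2T(A,B)=E(A)=d^{422}E$ and $q(jd+2)d^{-j}\le1/2$. Summing over $v$ and applying Proposition~\ref{prop:equi}, we get $H-3\le q^3+2qd^{422}E+H/2$. The claim follows.
\end{proof}

\begin{proposition}\label{prop:arch}
We have $E\ge(dH)^{-C}$.
\end{proposition}

\begin{proof}
Let $j\ge1$ be minimal with $d^j\ge100(jd+2)^2H^2$. Then $d^j\le(dH)^C$. Use case (II) of \S\ref{sec:fibers}, and put $T=T(A,B)$ and $\rho=(A/B)(\infty)$. By \eqref{eq:comp} and \eqref{eq:rho}, $T\le d^{j+3}E$.

Let $v$ be Archimedean. The function $U_y(z)$ is continuous and plurisubharmonic in $(y,z)$. Hence
\[
\Psi(y)=\max_{f(z)=f(y)}U_y(z)
\]
is continuous and subharmonic. As $y\to\infty$, the ratios $z/y$ tend to the $d$-th roots of unity, and $A(x)/y\to\rho$ whenever $B(x)=y$. Thus $\Psi(y)-\log|y|$ tends to $\max_{\zeta^d=1}\log|\zeta-\rho|$. The mean of $|\zeta-\rho|^2$ over these $\zeta$ is $1+|\rho|^2\ge2|\rho|$. So \eqref{eq:jensen2} gives
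\[
\int\Psi\,d\mu\ge\tfrac12\log(2|\rho|).
\]

For an upper bound, let $z\in\cK$ and let $\omega$ be the uniform probability measure on the circle of radius $r$ about $z$. By Lemma~\ref{lem:green}(2), $\int G\,d\omega\le d^{-j}H_v$. The function $\chi=\log\max(|\cdot-z|,r)-G$ has Laplacian $\omega-\mu$, and
\[
\|\chi\|^2=-\log r+2\int G\,d\omega\le(jd+2)H_v .
\]
By \eqref{eq:CS} and \eqref{eq:Gnu},
\[
U_y(z)\le\int U_y\,d\omega\le\sqrt{(jd+2)H_v}\,\|U_y-G\|+\overline G(y)+2d^{-j}H_v .
\]
For $y\in\cK$ this bounds $\Psi(y)$. Apply $\Av_i$ and pass to the lower limit to get
\[
\tfrac12\log(2|\rho|_v)\le\sqrt{(jd+2)H_v\cD_v}+T_v(A,B)+2d^{-j}H_v .
\]
Now sum over the Archimedean places. By \eqref{eq:rho} and the product formula, $\sum_{v\mid\infty}\log|\rho|_v\ge-T$. The Cauchy--Schwarz inequality, Proposition~\ref{prop:equi} and the choice of $j$ give
\[
\tfrac12\log2\le\sqrt{2(jd+2)HT+\tfrac1{100}}+\tfrac32T+\tfrac1{50}.
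\]
This fails if $(jd+2)HT\le1/100$. Hence $T\ge d^{-j}$, and $E\ge d^{-2j-3}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
By Lemma~\ref{lem:contact}, hypothesis \eqref{eq:hyp} holds. Apply Proposition~\ref{prop:big} if $H\ge2q^4$, and Proposition~\ref{prop:arch} otherwise. We obtain an absolute integer $C_0\ge1$ such that \eqref{eq:hyp} implies
\begin{equation}\label{eq:gap}
H\le RE,\qquad R=d^{C_0}.
\end{equation}
The theorem now follows from \eqref{eq:pairing}.
\end{proof}

\subsection{Counting small points}\label{sec:count}
Put $F=E+H$, and let $h_{\mathrm W}$ be the Weil height.

\begin{lemma}\label{lem:weil}
For $y\in\Qb$ we have $h_{\mathrm W}(y)\le\h_g(y)+3F$.
\end{lemma}

\begin{proof}
By \eqref{eq:jensen} and \eqref{eq:ET},
\[
\sum_{g(x)=0}G(x)=\int\log|g|\,d\mu-\log|\lambda|\le T_v(g)+H_v-\log|\lambda|\le E_v+H_v .
\]
So the roots of $g$ satisfy $\log|x|\le E_v+2H_v$. We also have $\log|\lambda|\ge-E_v$. Put $c_v=E_v+3H_v$. If $\log|y|>c_v$, then $|g(y)|\ge|\lambda|(2^{-\iota}|y|)^D$, and therefore
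\[
\log|g(y)|-c_v\ge D(\log|y|-c_v).
\]
Iterating, we find that $\log^+|y|\le G_{g,v}(y)+c_v$ for all $y$. Now sum over $v$.
\end{proof}

This comparison of heights is too weak for us, because its error term exceeds $E$. The next lemma divides the error by $n$, at the cost of fewer than $n$ exceptional points.

\begin{lemma}\label{lem:outliers}
Let $n\ge2$ with $n^3\le D$. If $y_1,\dots,y_n\in\Qb$ are distinct and $\h_g(y_i)\le F/n^2$ for all $i$, then $\sum_i\h_f(y_i)\le23F$.
\end{lemma}

\begin{proof}
Let $L$ be the polynomial of degree less than $n$ with $L(y_i)=g(y_i)$. Lagrange's formula gives $\log|L(z)|\le l_v+n\log^+|z|$, where
\[
l_v=\sum_i\bigl(\log^+|g(y_i)|+\log^+|y_i|\bigr)+\sum_{i<i'}\log^+\frac1{|y_i-y_{i'}|}+2n\iota .
\]
By Lemma~\ref{lem:weil}, $h_{\mathrm W}(y_i)\le4F$ and $h_{\mathrm W}(g(y_i))\le DF/n^2+3F$. Hence $\sum_vl_v\le DF/n+9n^2F\le10DF/n$.

Set $t=t_v=2(l_v+nH_v)/D$. On $\{G=t\}$ we have $\log|L|\le Dt$, and so
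\[
\log|g-L|\le\max(G\circ g,DG)+2H_v .
\]
Integrate against $\mu_t$. The polynomial $g-L$ has degree $D$ and leading coefficient $\lambda$, and it vanishes at each $y_i$. Applying \eqref{eq:jensen} on the left and \eqref{eq:jensen2} on the right gives
\[
\log|\lambda|+(D-n)t+\sum_iG(y_i)\le Dt+T_v(g)+2H_v .
\]
Thus $\sum_iG(y_i)\le nt_v+E_v+2H_v$. Since $n\sum_vt_v\le21F$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:sylvester}
At most $d^CD\log D$ points $x\in\Qb$ satisfy $2dD\,\h_f(x)+\h_f(g(x))\le E/8$.
\end{lemma}

\begin{proof}
For $j\ge1$ write $l=j+\lceil\log_dD\rceil$. Take the least $j$ with $d^j>24dlR$; then $d^j\le d^C\log D$. Let $A=f^j\circ g$ and $B=f^l$. Their degrees satisfy $a\le b<da$. We show that there cannot be $N=a+b$ distinct points $x_1,\dots,x_N$ as in the statement.

We use the basis of polynomials adapted to $f$ from \cite{Ben07}. For $0\le i<b$ with base-$d$ digits $i_0,\dots,i_{l-1}$, let $p_i(z)=\prod_s(f^s(z))^{i_s}$. This polynomial is monic of degree $i$, and $\log|p_i|\le iG+(d-1)lH_v$.

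Let $\xi,\xi'\in\C_v$ have absolute value at most $e^{H_v}$. Evaluate the $N$ polynomials
\[
p_i\cdot(A-\xi)\quad(0\le i<b),\qquad p_i\cdot(B-\xi')\quad(0\le i<a)
\]
at $x_1,\dots,x_N$. Up to sign, the determinant of the resulting matrix is the Vandermonde determinant $\Pi=\prod_{s<s'}(x_s-x_{s'})$ times the Sylvester resultant $\prod_{B(z)=\xi'}(A(z)-\xi)$. Bounding the entries row by row gives
\[
\log|\Pi|+\sum_{B(z)=\xi'}\log|A(z)-\xi|\le\iota N\log N+\sum_{s=1}^N\Bigl(2bG(x_s)+d^jG(g(x_s))+(dl+1)H_v\Bigr).
\]
By continuity we may integrate against $\mu$, first in $\xi$ and then in $\xi'$. The left side becomes $\log|\Pi|+bd^jT_v(g)$. Sum over $v$, apply the product formula to $\Pi$, and divide by $N\le2b$. We obtain
\[
\tfrac14d^jE\le\log N+\tfrac18d^jE+(dl+1)H .
\]
Hence $d^jE\le24dlH$. This contradicts \eqref{eq:gap} and the choice of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
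We use only \eqref{eq:hyp}. Put $n=1000R$, and replace $g$ by its first iterate of degree at least $n^3$. This preserves \eqref{eq:hyp}, $\h_g$ and $\langle f,g\rangle$, and it multiplies $D$ by at most $n^3$. By \eqref{eq:pairing}, it suffices to count the set
\[
S=\{x\in\Qb:\h_f(x)+\h_g(x)\le E/(n^2D)\}.
\]
Every $y\in g(S)$ satisfies $\h_g(y)\le F/n^2$. By \eqref{eq:gap}, $23F/n\le E/16$. So Lemma~\ref{lem:outliers} shows that fewer than $n$ points $y\in g(S)$ have $\h_f(y)>E/16$. They account for at most $nD$ points of $S$. All other points of $S$ satisfy the inequality of Lemma~\ref{lem:sylvester}. Thus $|S|\le nD+d^CD\log D$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:prep}}\label{sec:complex}
Let $f,g\in\C[z]$ with $\Prep(f)\ne\Prep(g)$, and conjugate so that $f$ is monic. If $(f,g)$ is a monomial pair, there is only one common preperiodic point. Otherwise $k\le d^2D$ by Lemma~\ref{lem:contact}.

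Let $S$ be a finite set of common preperiodic points. Consider the $\Qb$-algebra generated by the coefficients of $f$ and $g$, the points of $S$, the inverses of their nonzero differences, $\lambda^{-1}$ and $c^{-1}$. It contains the coefficients of $\phi$. Being finitely generated, it has a homomorphism to $\Qb$. This specialization preserves the degrees and the order of contact, and it maps $S$ injectively to a set of common preperiodic points. The specialized pair satisfies \eqref{eq:hyp}, so the proof of Theorem~\ref{thm:small} gives $|S|\le d^CD\log D$. \qed

\subsection{Proof of Proposition~\ref{prop:sharp}}\label{sec:examples}
We use that $\Prep(f)$ is a nonempty bounded subset of $\C$, so no nonzero translation preserves it.

(1) Normalize $f$ as in Section~\ref{sec:potentials}, and let $g=f^m+1$ with $D=d^m$. Then $g(\Prep(f))=\Prep(f)+1$, so $\Prep(g)\ne\Prep(f)$. The two maps have no common finite fixed point, so they are not a monomial pair. By \eqref{eq:ET}, \eqref{eq:comp} and Lemma~\ref{lem:green}(2) with $j=0$, we have $E(g)=2T(z+1)\le2H$. Now apply \eqref{eq:pairing}. For $f=z^d$ and any $D$, take $g=z^D+1$, for which $E(g)\le2\log2$.

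(2) Fix $f$ and distinct points $x_0,\dots,x_D\in\Prep(f)$. Let $g=x_1+\lambda\prod_{i=1}^D(z-x_i)$, with $\lambda$ chosen so that $g(x_0)\notin\Prep(f)$. Then $\Prep(g)\ne\Prep(f)$, and both sets contain $x_1,\dots,x_D$.

(3) Let $I$ be the set of the $d$ integers of absolute value less than $d/2$. Put
\[
f=1+\prod_{i\in I}(z-i),\qquad g=-f^m,\qquad D=d^m .
\]
Both maps send $I$ into itself, and $f(-z)=2-f(z)$. If $f^{m+1}(x)\in I\cap(2-I)$, then $f(g(x))\in I$, and so $g(g(x))\in I$. Thus $x$ is preperiodic for both maps. The set $I\cap(2-I)$ has $d-2$ elements, and $f^{m+1}$ has $dD-1$ finite critical points counted with multiplicity. So there are more than $(d-3)dD$ such points $x$.

If $\Prep(f)$ were equal to $\Prep(g)$, it would be preserved by $z\mapsto-z$. Applying $f$, it would also be preserved by $z\mapsto2-z$, and hence by a nonzero translation. This is impossible. \qed

\end{document}
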